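\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathsf H}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\begin{document}
\title{Instability of large equilibria in the liquid drop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

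\begin{abstract}
We study critical points of Gamow's energy
\[
\mathcal E(\Omega)=\mathrm{Per}(\Omega)+\frac12\int_\Omega\int_\Omega\frac{dx\,dy}{|x-y|}
\]
among sets $\Omega\subset\R^3$ of fixed volume. We prove that the diameter of every critical point with nonnegative second variation is bounded by a universal constant. In particular, there are no local minimizers of large volume. No assumption is made on the symmetry, topology or area of the boundary.
\end{abstract}
\maketitle

\section{Introduction}

The liquid drop model \cite{Ga} describes an atomic nucleus as an incompressible, uniformly charged fluid held together by surface tension. In suitable units, a nucleus of shape $\Omega\subset\R^3$ has the energy
\begin{equation}\label{energy}
\mathcal E(\Omega)=P+D,\qquad P=\mathrm{Per}(\Omega),\qquad D=\frac12\int_\Omega\int_\Omega\frac{dx\,dy}{|x-y|},
\end{equation}
and its volume $V=|\Omega|$ is prescribed.

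Chodosh and Gianocca \cite{CG} recently showed that minimizers exist exactly for $V\le V_*\approx3.51$, and that they are balls. This does not limit the size of a nucleus, because heavy nuclei are only metastable. Indeed, the ball remains a local minimizer for $V<10$ and is unstable for $V>10$ \cite{BW,BC}. It is an old question whether other shapes can carry metastability to much larger sizes; Wheeler's toroidal and hollow nuclei, analysed by Wong \cite{Wo}, are the classical candidates. Non-spherical equilibria of large volume do exist \cite{RW,PMZ,DGM}. In this paper we show that every sufficiently large equilibrium, of whatever shape, is unstable.

\begin{remark}[The Coulomb interaction is borderline]
Averaging the second variation over volume preserving linear maps shows that a stable equilibrium satisfies $D\le2P$. For balls this is the condition $V\le10$. It does not suffice for large drops: a thin charged film in equilibrium satisfies $D=2P$ to leading order, whatever its shape. One therefore has to deal with films, rims, junctions and stacks of arbitrarily many layers.
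\end{remark}

\textbf{Notation.} We set $K=\overline\Omega$, $\Sigma=\partial\Omega$, $L=\operatorname{diam}\Omega$, $d=\dist(\cdot,K)$, $\mu=\chi_\Omega\,dx$ and $\sigma=\mathcal H^2|_\Sigma$. The outer normal is $n$, the second fundamental form is $A$, and $H=\dv_\Sigma n$. Double integrals are taken with respect to $d\mu(x)\,d\mu(y)$. In them $z=x-y$, $\hat z=z/|z|$, $\delta f=f(x)-f(y)$ and $G(z)=1/|z|$. We write $x=(x',x_3)$ and $\HH f=\dv(\nabla f/\sqrt{1+|\nabla f|^2})$ for $f=f(x')$. The symbols $\ls$, $\gs$, $\sim$ denote inequalities up to constants.

\section{Setting and statement of results}

\textbf{Setting.} A bounded open set $\Omega$ with smooth boundary is an \emph{equilibrium} if, for some $\lambda\in\R$,
\begin{equation}\label{EL}
H=u\quad\text{on }\Sigma,\qquad\text{where } u:=\lambda-G*\mu,\quad \Delta u=4\pi\mu .
\end{equation}
It is \emph{stable} if its second variation \cite{AFM,BC}
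\[
Q(\phi)=\int_\Sigma|\nabla\phi|^2-(|A|^2+\partial_nu)\phi^2\,d\sigma+\int_\Sigma\int_\Sigma\frac{\phi(x)\phi(y)}{|x-y|}\,d\sigma\,d\sigma
\]
is nonnegative whenever $\int\phi\,d\sigma=0$. We write $Q(\phi,\psi)=\int\psi\,J\phi\,d\sigma$, so that $J$ is the linearization of $H-u$.

\textbf{Main results.}

\begin{theorem}[Size of stable equilibria]\label{main}
There is a universal constant $L_0$ such that every stable equilibrium has diameter at most $L_0$.
\end{theorem}

Volume constrained $L^1$-local minimizers of \eqref{energy} are bounded and have smooth boundary (\cite[Theorem 2.7]{BC}, \cite{Ju}). They are therefore stable equilibria, and we obtain:

\begin{corollary}[No large metastable nuclei]
There is $V_0<\infty$ such that \eqref{energy} has no stable equilibrium and no local minimizer of volume $V>V_0$.
\end{corollary}

The proof is by compactness and gives no value for $V_0$. It does not decide whether balls are the only stable equilibria.

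\textbf{Comparison to previous results.} The nonexistence theorems \cite{KM,LO,FKN,CG} compare $\Omega$ with a configuration of distant pieces, so they apply only to global minimizers. Julin \cite{Ju} identified the stable critical sets in the regime of small volume. For the equilibria bifurcating from the ball and for other non-minimizing ones, see \cite{Fr,DGM,PFM}. To our knowledge, no bound on the size of local minimizers was known.

\textbf{Strategy.} We first bound curvature and area at the unit scale. We then show that a stable drop has no slender parts, because their logarithmically large self-energy would make them buckle. The linear deformations are almost in the kernel of $Q$, and this forces $\Sigma$ to be almost umbilic. At a suitable scale we find that $\Omega$ is a single thin spherical shell, which is unstable at the next order.

Several ideas have well-known antecedents. Averaging over test fields goes back to Lawson and Simons \cite{LS}, and the cancellation for translations is Earnshaw's. The area blow-up set and its maximum principle are due to White \cite{Wh}. Proposition \ref{area} is an analogue of the tubular neighborhood theorem in \cite{MR}, and the chain argument in Lemma \ref{select} is a variant of Domar's \cite{Do}. The instability of round shells is classical \cite{Wo}. Besides standard elliptic theory, we use the following results.
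\begin{itemize}
\item[(R1)] A complete surface of constant mean curvature in $\R^3$ with $\int|\nabla\phi|^2\ge\int|A|^2\phi^2$ for all compactly supported $\phi$ is a plane \cite{FS,LR}. There is no complete one-sided stable minimal surface in $\R^3$ \cite{Ros}.
\item[(R2)] A complete embedded minimal surface of bounded curvature in $\R^3$ is proper, and two disjoint ones are parallel planes \cite{BJO,Ro}.
\item[(R3)] If $w\ge0$ is continuous, subharmonic and of polynomial growth in $\R^3$, then $\{w>0\}$ has finitely many components \cite{FH}.
\end{itemize}

\section{Proofs}

\subsection{Preliminaries}

We suppose that there is a sequence of stable equilibria with $L\to\infty$ and derive a contradiction. We drop the index and pass to subsequences without comment. Constants do not depend on the index, and all limits are taken along the sequence. We put $U(x,r)=\sup_{B_r(x)}|u|$.

With $T=\frac1{8\pi}(|\nabla u|^2I-2\nabla u\otimes\nabla u)$, equation \eqref{EL} gives, for $X\in C^1_c$,
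\begin{equation}\label{first}
\int\dv_\Sigma X\,d\sigma-\int u\dv X\,d\mu=\int X\cdot\nabla u\,d\mu=\frac12\iint\frac{z\cdot\delta X}{|z|^3}=\int T:\nabla X\,dx .
\end{equation}
In particular $|\int\dv_\Sigma X\,d\sigma|\ls\int|\nabla X|\,d\ee$, where $\ee=|\nabla u|^2dx+|u|\mu$. The letter $S$ runs through an orthonormal basis of the traceless symmetric matrices, so that
\begin{equation}\label{sumS}
\sum_S(a\cdot Sb)(c\cdot Se)=\tfrac12(a\cdot c)(b\cdot e)+\tfrac12(a\cdot e)(b\cdot c)-\tfrac13(a\cdot b)(c\cdot e).
\end{equation}

\begin{lemma}[Translations and linear maps]
The set $\Omega$ is connected, and
\begin{equation}\label{linear}
0\le\sum_SQ(Sx\cdot n)=\tfrac43(2P-D)=4\int u\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Along the flow $e^{tS}$ we have $P''=\int2|Sn|^2-(n\cdot Sn)^2d\sigma$ and $D''=\frac12\iint(3(\hat z\cdot S\hat z)^2-2|S\hat z|^2)G$. Summing over $S$ and using \eqref{first} with $X=x$ gives \eqref{linear}.

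If $\Omega$ is disconnected, choose a component $\Omega_1$ such that another component lies in the unbounded component of $\R^3\setminus\Omega_1$. Let $v_1$ be the potential of $\Omega_1$ and $\phi_i=n_i\chi_{\partial\Omega_1}$. Since $Jn_i=0$, we get $\sum_iQ(\phi_i)=\int_{\Omega\setminus\Omega_1}\Delta v_1=0$. By stability each $J\phi_i$ is constant. On $\Sigma\setminus\partial\Omega_1$ it equals $-\partial_iv_1$. So $\nabla v_1$ is constant in $\Omega\setminus\Omega_1$, and by analyticity also near infinity, which is absurd.
\end{proof}

\subsection{The unit scale}

If $A$ and $\nabla u$ are bounded, then $\Sigma$ is locally a disjoint union of graphs over discs of fixed size, which we call \emph{sheets}. A sheet solves $\HH f=u$ if the liquid is above it and $\HH f=-u$ otherwise. Sheets are thus bounded in $C^{2,\alpha}$, and they converge to complete immersed surfaces, the \emph{leaves}. The difference of two equally oriented sheets solves a linear elliptic equation with bounded coefficients. By Harnack's inequality, if they coalesce at one point, then they and all sheets between them coalesce along a whole leaf. A \emph{film} is the liquid between two consecutive sheets $f_-<f_+$, its \emph{faces}. Its thickness $h=f_+-f_-$ solves
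\begin{equation}\label{thick}
\dv(a\nabla h)=-(u_++u_-),
\end{equation}
where $u_\pm$ are the values on the faces and $a$ is uniformly elliptic and bounded in $C^{1,\alpha}$.

\begin{lemma}[Curvature and field]
We have $|A|\ls1$ on $\Sigma$ and $|\nabla u|\ls1$ in $\R^3$.
\end{lemma}

\begin{proof}
The maximum of $|\nabla u|$ is attained on $\Sigma$. Suppose that $M=\max_\Sigma(|A|+|\nabla u|^{1/2})\to\infty$, and dilate by $M$ about a maximum point. Then $u/M$ converges in $C^1_{loc}$ to an affine function with gradient $g$, and the Coulomb term of $Q$ disappears. The constraint $\int\phi=0$ can be met by adding $j$ distant bumps of amplitude $O(1/j)$, at cost $O(1/j)$. So on every leaf
\[
\int|\nabla\phi|^2\ge\int(|A|^2+g\cdot n)\phi^2\qquad\text{for all compactly supported }\phi.
\]
If $g=0$, the leaves are planes by (R1), contrary to the normalization.

Let $g\ne0$. If three consecutive sheets coalesced, then $H=-H$ on the leaf. It would be the zero plane of the affine function and would occur with normal $g/|g|$, violating the inequality. The same applies after slowly diverging translations. Hence the limit has uniformly bounded area in unit balls.

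The function $\psi=g\cdot n$ solves $\Delta\psi+(|A|^2+\psi)\psi=|g|^2$. Testing with $\phi=e^{-\eps|x|}\psi_+$ gives $\int e^{-2\eps|x|}(\eps^2\psi_+^2-|g|^2\psi_+)\ge0$, so $\psi\le0$. The equation then gives $\psi<0$ on all leaves. But $u/M\le\sqrt2$ in $\Omega$ by the maximum principle. A ray in direction $g$ starting in $\Omega$ therefore leaves $\Omega$ within bounded distance, at a point where $\psi\ge0$. This is a contradiction.
\end{proof}

It follows that $\mu(B_\rho)\ls\rho^2$, so every point of $K$ is within bounded distance of $\Sigma$. Consequently $|u|\le C$ on $K$, $u\ge-C$ in $\R^3$, and $-C\le\lambda\ls L$.

\begin{lemma}[Thin films]\label{flat}
If the thickness of a film tends to zero along a whole leaf, then the leaf is a plane on which $u$ vanishes.
\end{lemma}

\begin{proof}
The faces have opposite orientations, so $H=u=0$ on the leaf. Test $Q$ with $X\cdot n$ on both faces, where $X$ is a compactly supported normal field of the leaf. The mean value, the Coulomb term and the term with $\partial_nu$ cancel in the limit. So the leaf is a stable minimal surface, and (R1) applies.
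\end{proof}

The next estimate is a maximum principle for the distance between films. It is proved in the appendix, using only the lemmas above.

\begin{proposition}[Area bound]\label{area}
There is $c>0$ such that no normal segment of length $c$ crosses three films. In particular $\sigma(B_1(x))\ls1$ for all $x$.
\end{proposition}

\begin{lemma}[Bounded potentials]\label{bounded}
Let $0\in\Sigma$ and suppose that $u$ converges locally to a bounded function. Then the limit is zero, $\mu\to0$ locally, and all leaves are planes.
\end{lemma}

\begin{proof}
We work in the limit, where $u=c-v$ with $v=G*\mu$. Since $\sum_j2^{-j}\mu(B_{2^j})<\infty$, we have $\mu(B_{4R})\log R=o(R)$ along a sequence $R\to\infty$. For half of all $t\in[R,2R]$ the integral $\int_{B_{4R}}(1+||y|-t|)^{-1}d\mu$ is then $o(1)$, and so is $v$ on $\partial B_t$. As $v\ge0$ is superharmonic and Lipschitz, $v$ and $\mu$ tend to zero locally around each point of these spheres. Each sphere meets $K$. By Lemma \ref{flat}, $c=0$, and near each sphere there is an almost flat disc of diverging radius. Thus $\sigma(B_{3R})/R\to\infty$.

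Suppose that $\mu\ne0$, so that $H=-v<0$. We claim that $\int_{B_1(x)}|H|\,d\sigma\ls\mu(B_2(x))$. This is trivial for a sheet with a definite volume of liquid behind it. Any other sheet is a face of a film, and it suffices to test \eqref{thick} with a cutoff function, since $u_\pm$ have the same sign. On $B_R$ we have $v\gs\mu(B_{R+3})/R$. The claim therefore gives $\sigma(B_R)\ls R$, a contradiction. So $\mu=0$, and Lemma \ref{flat} applies.
\end{proof}

\begin{lemma}[Weak fields]\label{weak}
Let $0\in\Sigma$ and $|\nabla u|\le E\to0$ on balls $B_R$ with $R\to\infty$. On bounded sets, $\Omega$ then consists of films converging to parallel planes, say horizontal ones. Each $h/E$ converges in $C^2$ to a constant, $u=o(E)$ on $K$, and
\begin{equation}\label{profile}
\nabla u=\Big(\mathrm{const}+4\pi\int_0^{x_3}\chi_\Omega(x',t)\,dt\Big)e_3+o(E).
\end{equation}
In any coordinates in which the slope is bounded, $f=\frac12(f_++f_-)$ satisfies
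\begin{equation}\label{force}
-16\pi\,\HH f=|(\nabla u)_+|^2-|(\nabla u)_-|^2+o(E^2).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{bounded} gives the planes. Since $\mu(B_1(x))\ls E$, testing \eqref{thick} yields $|u|\ls E$ on $K$, and then $h=O(E)$ in $C^{2,\alpha}$. The limits $w$ of $u/E$ and $g_j$ of $h_j/E$ solve
\begin{equation}\label{system}
\Delta w=4\pi\sum_jg_j\,\mathcal H^2|_{\Pi_j},\qquad-\Delta g_j=2w\ \text{ on }\Pi_j .
\end{equation}
Here the $g_j$ are uniformly bounded, $w$ is Lipschitz, and boundedly many planes $\Pi_j$ meet each unit ball. Testing with $\eta^2w$ gives
\[
\int\eta^2|\nabla w|^2+\sum_j\int_{\Pi_j}\eta^2|\nabla g_j|^2\ls\int|\nabla\eta|^2w^2+\sum_j\int_{\Pi_j}|\nabla\eta|^2g_j^2 .
\]
Applied to successive horizontal derivatives on large balls, this shows that $w$ and $g_j$ are polynomials in $x'$. So $g_j$ is constant and $w=0$ on $\Pi_j$. Then $\nabla'w$ is bounded, harmonic and zero on a plane, so it vanishes.

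The potential of a piece of film is an average of single layer potentials on the graphs $f_-+th$, $0\le t\le1$. These graphs converge in $C^{1,\alpha}$ and the densities $h/E$ converge in $C^\alpha$. The gradients therefore converge uniformly on either side, which proves \eqref{profile}. Integrating \eqref{profile} across the film gives $8\pi(u_+-u_-)=|(\nabla u)_+|^2-|(\nabla u)_-|^2+o(E^2)$. Finally $u_--u_+=\HH f_++\HH f_-=2\HH f+o(E^2)$.
\end{proof}

\subsection{Absence of slender parts}

We need variations which transport the charge but are not divergence free. With $p=I-n\otimes n$, define the quadratic forms
\[
\PP(X)=\int(\dv_\Sigma X)^2-\operatorname{tr}[(p\nabla X)^2]+|p\nabla X^Tn|^2\,d\sigma,\qquad
\CC(X)=\frac12\iint\delta X\cdot\nabla^2G\,\delta X,
\]
and $\BB=\PP+\CC$.

\begin{lemma}[Transport of charge]\label{transport}
There is a linear map $X\mapsto\psi_X$ into the functions of mean zero on $\Sigma$, with $\psi_X=X\cdot n$ if $\dv X=0$ in $\Omega$, such that the following holds. If $X$ is supported in $B_r(x_0)$, $r$ is large and $|\nabla X|+|\nabla^2X|\le1$, then
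\[
Q(\psi_X)=\BB(X)+O\big(\mu(B_r(x_0))\log(2+U(x_0,4r))\big).
\]
\end{lemma}

\begin{proof}
Fix a bump function $k\ge0$ with $k*\sigma\gs1$ on $K$. Set $\nu=k*\big(\frac{\dv X}{k*\sigma}\mu\big)$ and $\psi_X=X\cdot n-\nu$. Let $I(\varrho)=\int G*\varrho\,d\varrho$ and $t_X(x)=\int\delta X\cdot\nabla G\,d\mu(y)$. Differentiating $\mathcal E-\lambda V$ and $H-u$ along $\mathrm{id}+tX$ gives
\begin{align*}
Q(X\cdot n)&=\BB(X)+I(\mu\dv X)+2\int t_X\dv X\,d\mu+O(\mu(B_r)),\\
J(X\cdot n)&=G*(\mu\dv X)+t_X+O(1).
\end{align*}
Moreover $\int|\nu|+\nu^2+|\nabla\nu|^2\,d\sigma\ls\mu(B_r)$. With $\varrho=\mu\dv X-\nu\sigma$ we obtain
\[
Q(\psi_X)=\BB(X)+I(\varrho)+2\int t_X\,d\varrho+O(\mu(B_r)).
\]
The measure $\varrho$ is a superposition of dipoles of bounded length and total weight $O(\mu(B_r))$. Distant dipoles interact like $|z|^{-3}$, so $I(\varrho)\ls\mu(B_r)$. Put $U=2+U(x_0,4r)$. Since $\mu(B_\rho)\ls\min(\rho^2,U\rho)$ for balls in $B_{3r}$, the charge in $B_{2r}$ contributes $O(\log U)$ to $\nabla t_X$. The remaining charge has a potential which is harmonic in $B_{2r}$ with oscillation $O(U)$. It contributes $O(U/r)=O(1)$ near $B_r$.
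\end{proof}

\begin{lemma}[Shear]\label{shear}
Let $r$ be large, and let $\Pi:B_{3r}(x_0)\to\R^3$ satisfy $|\nabla\Pi|+|\nabla^2\Pi|\ls1$ and $|\Pi-\mathrm{id}|\le r/10$. There is a cutoff function $\chi_{B_r}\le\eta\le\chi_{B_{2r}}$ such that, with $w=\delta\Pi$,
\[
\iint\eta(x)\eta(y)\,e^{-\frac{|w|^2}{2r^2}}\,\frac{3(\hat z\cdot w)^2-|w|^2}{|z|^3}\ls\sigma(B_{2r}\cap\{\nabla\Pi\ne0\})+\mu(B_{2r})\log(2+U(x_0,8r)).
\]
\end{lemma}

\begin{proof}
Take $\eta$ to be a function of $(\Pi-x_0)/r$. Apply Lemma \ref{transport} and stability to the real and imaginary parts of $r^2\eta\,(\xi\times e_j)e^{i\xi\cdot\Pi}$. Sum over $j$ and average over a centred Gaussian vector $\xi$ with covariance $r^{-2}I$. Since $\nabla^2G$ is traceless, $\sum_j(\xi\times e_j)\cdot\nabla^2G(\xi\times e_j)=-\xi\cdot\nabla^2G\,\xi$, which has mean zero. It remains to use
\begin{gather*}
|\delta(\eta e^{i\xi\cdot\Pi})|^2=(\delta\eta)^2+2\eta(x)\eta(y)(1-\cos\xi\cdot w),\\
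r^4\,\mathbb E\big[(1-\cos\xi\cdot w)\,\xi\cdot\nabla^2G\,\xi\big]=e^{-|w|^2/2r^2}\,w\cdot\nabla^2G\,w. \qedhere
\end{gather*}
\end{proof}

Let $q(x,r)=\mu(B_r(x))/r$ be the charge per length and $N(x,r)=\int_0^rq(x,t)\,dt/t$. The mean of $u$ over $\partial B_r(x)$ is $u(x)+N(x,r)$. For $x\in K$ it follows that $N(x,r)\le U(x,r)+C$ and $U(x,r)\ls1+N(x,2r)$. A ball with $N\gg1+q$ contains a slender part of the drop.

\begin{lemma}[Area of slender parts]\label{thin}
There is $C_1$ such that if $x\in K$ and $N=N(x,r)\ge C_1(1+q(x,r))$, then $\sigma(B_{r/4}(x))\ls N\mu(B_r(x))$.
\end{lemma}

\begin{proof}
Let $x=0$, $\mu'=\mu|_{B_r}$ and $v'=G*\mu'$. The function $u+v'\ge-C$ is harmonic in $B_r$. By Harnack's inequality it is comparable to $N$ in $B_{3r/4}$. In that ball, therefore, $v'\ls N$, and $v'\gs N$ on $K$.

For $\Psi=|\cdot|*\mu'$ we have $|\nabla\Psi|\le qr$ and $|\nabla^2\Psi|\ls v'$, and the trace of $\nabla^2\Psi$ on any plane is at least $v'$. Put $\phi=\Psi-\Psi(0)+cN(r^2/9-|\cdot|^2)$ with $c$ small and then $C_1$ large. Then $\phi\gs Nr^2$ in $B_{r/4}$, $\phi<0$ outside $B_{r/2}$, and $\dv_\Sigma\nabla\phi\gs N$ in $B_{r/2}$. The field $X=\phi_+^2\nabla\phi$ satisfies $\dv_\Sigma X\gs N\phi_+^2$ and $|\nabla X|\ls N^3r^4$. In \eqref{first} we split $u=(u+v')-v'$ and symmetrize the second part. This gives $\int\dv_\Sigma X\,d\sigma\ls N^3r^4\cdot N\mu(B_r)$.
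\end{proof}

\begin{proposition}[No slender parts]\label{link}
For $x\in K$ and $r\le L$ we have $N(x,r)\ls1+q(x,r)$.
\end{proposition}

\begin{proof}
Let $(x_0,r)$ maximize $N/(1+q)$, and suppose that the maximum diverges. Write $N,q$ for the values there, $B=B_{r/100}(x_0)$ and $\mu'=\mu|_{B_r(x_0)}$. As in Lemma \ref{thin}, $G*\mu'\ls N$ in $3B$, and $N(y,\rho)\ge cN-qr/\rho$ for $y\in K\cap3B$ and $\rho\le r/2$. Set
\[
\MM_\rho(y)=\sup_{t>\rho}\mu'(B_t(y))/t,\qquad\MM=\MM_0 .
\]
By Vitali's lemma, if $\MM_\rho(y)\le c\Lambda$, then
\begin{equation}\label{vitali}
\{\MM>\Lambda\}\cap B_{2\rho}(y)\ \text{is covered by balls of total radius}\ \ls\rho\,\MM_\rho(y)/\Lambda .
\end{equation}

\emph{Step 1: Area.} We claim that
\begin{equation}\label{goodarea}
\sigma(\{\MM\le t\}\cap3B)\ls t\,qr\qquad\text{for }1\le t\le cN.
\end{equation}
Let $\ell=\dist(\cdot,\{u\ge C_2t\})$ with $C_2$ large. At a point $y\in\Sigma$ of the set in question, $\ell\le r/10$ and $N(y,\ell/2)\sim C_2t$. Lemma \ref{thin} gives $\sigma(B_{\ell/8}(y))\ls t\mu(B_{\ell/2}(y))$. As $\ell$ is $1$-Lipschitz, we can sum over a cover with bounded overlap.

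Since $K$ is connected, \eqref{vitali} shows that $F_0=K\cap\frac12B\cap\{\MM\le C(1+q)\}$ has one-dimensional content $\gs r$. Near each of its points there is a unit piece of $\Sigma$ on which $\MM\ls1+q$. So \eqref{goodarea} gives $q\gs1$. We have not yet used maximality. Thus $q(y,\rho)\gs1$ whenever $y\in K$, $\rho\le L$ and $N(y,\rho)$ is large.

\emph{Step 2: Energy.} Fix a small $\theta>0$. For $y\in F_0$ define $\rho=o(r)$ by $N(y,\rho)=\theta N$. Maximality and Step 1 give $\mu(B_\rho(y))\gs\theta q\rho$. The union of these balls therefore has charge $\gs\theta qr$. For $x\in K\cap B_\rho(y)$ we have $\MM_\rho(x)\ls q$ and $N(x,\rho)\ls\theta N$, whereas $N(x,r/400)\gs N$. Hence the pairs in $B\times B$ with $\MM_{|z|}(x)\le Cq$ contribute at least $cNqr$ to $\iint G$.

\emph{Step 3: Freezing the dense parts.} Fix a small $\eps>0$. All pairs in $2B\times2B$ contribute $O(Nqr)$. By the pigeonhole principle there is $\Lambda$ with $q\ll\Lambda\ll N$ such that those with $\eps^2\Lambda\le\MM_{|z|}(x)\le3\Lambda$ contribute $o(Nqr)$.

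Let $d_*$ be the path distance which does not count length in $\{\MM>\Lambda\}$. By \eqref{vitali}, $d_*(x,y)\ge|x-y|/2$ on $F=\{\MM\le\eps\Lambda\}$. Extend the identity of $F$ to a $d_*$-Lipschitz map on $\R^3$, and let $\Pi$ be its mollification at scale one. If $\MM_{|z|}(x)>3\Lambda$, then $w=\delta\Pi=0$. If $\MM_{|z|}(x)<\eps^2\Lambda$, then $x$ and $y$ are within $C\eps|z|$ of $F$ by \eqref{vitali}, so $|w-z|\ls\eps|z|+1$. Likewise $|\Pi-\mathrm{id}|=o(r)$. Pairs at bounded distance contribute $O(qr)$, and $\nabla\Pi\ne0$ only where $\MM\ls\Lambda$. Lemma \ref{shear} and \eqref{goodarea} now give $Nqr\ls(\Lambda+\log N)qr$, which is false.
\end{proof}

Since $r\partial_rN=q$, we conclude that for some $\alpha>0$, all $x\in K$ and $\rho\le r\ls L$,
\begin{equation}\label{holder}
U(x,\rho)\ls1+(\rho/r)^\alpha U(x,r),\qquad U(x,r)\ls1+\mu(B_{2r}(x))/r,\qquad\lambda\ls1+V/L .
\end{equation}

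\subsection{Blow-downs and regularity}

A \emph{blow-down} is given by centres $x_0$ and scales $r,U\to\infty$, with $r\ls L$, such that $u(x_0+r\,\cdot)/U$ is locally bounded in a ball or in $\R^3$. By \eqref{holder} these functions converge locally uniformly to a subharmonic function $u_\infty\ge0$. It vanishes on the Hausdorff limit $K_\infty$ of the rescaled sets $K$ and is harmonic elsewhere. We normalize $\mu$ by $Ur$, and $\sigma$ and $\ee$ by $U^2r$. Then $\mu\to\mu_\infty=\Delta u_\infty/4\pi$. Testing $\Delta u\ge0$ with a cutoff function times $\min(u,t)+C$, and using \eqref{holder}, we find that locally
\begin{equation}\label{nearK}
\ee(\{d\le\rho\})\ls(\rho/r)^\alpha U^2r+Ur .
\end{equation}
So the gradients converge strongly in $L^2_{loc}$. Since $|\nabla u_\infty|\ls1/\dist(\cdot,K_\infty)$, it also follows that $\nabla u_\infty\in L^{2+\alpha/2}_{loc}$.

Let $Y\subset K_\infty$ be the closed set of points in all of whose neighborhoods the normalized area diverges. We may assume that the area is locally bounded off $Y$.

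\begin{lemma}[Barrier]\label{barrier}
Let $0\le u_\infty\le1$ in $B_1$. Then $u_\infty\le C\dist(\cdot,Y)$ in $B_{1/2}$, with $C$ universal. The same holds, with $C=C(h)$, if $Y$ is replaced by the support of a $2$-varifold in $K_\infty$ with mean curvature at most $h$.
\end{lemma}

\begin{proof}
If $\phi|_Y$ has a local maximum at $y$, then $\nabla^2\phi(y)$ has trace at most $h|\nabla\phi(y)|$ on some plane, where $h=0$ in the first case. For varifolds this is the usual maximum principle. For the blow-up set, make the maximum strict and insert $X=\zeta(\phi-\phi(y)+\eps)_+^2\nabla\phi$ in \eqref{first}, with a cutoff $\zeta$ which acts only off $Y$ (cf.\ \cite{Wh}).

Let $\varphi$ touch $d_Y=\dist(\cdot,Y)$ from below at $x\notin Y$, and let $y\in Y$ be a nearest point. Then $e^{\Lambda\varphi(\cdot+x-y)}$ has a local maximum on $Y$ at $y$. As $\Lambda\to\infty$, this bounds the trace of $\nabla^2\varphi(x)$ on $(x-y)^\perp$ by $h$. The second derivative along $x-y$ is nonpositive. Hence $\Delta d_Y\le h$ off $Y$. Now compare $u_\infty$ with $C'(d_Y-C''d_Y^2)+16|\cdot-x|^2$ in $B_{1/4}(x)\cap\{0<d_Y<c\}$.
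\end{proof}

\begin{lemma}[Charge needs area]\label{needs}
Let $B$ be a small ball centred on $\spt\mu_\infty$.
\begin{enumerate}
\item The normalized area in $B$ does not tend to zero.
\item For $1<s<2$, the $s$-dimensional content of the rescaled set $K$ in $B$ does not tend to zero.
\item If $U^2=o(r)$, then $\spt\mu_\infty\subset Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is Lemma \ref{shear} with $\Pi=\mathrm{id}$.

(2) Let $B=B_{2\rho}$. If the content tends to zero, so does the Riesz capacity. Mollified equilibrium measures $\nu$ then have mass tending to zero, while $p=|\cdot|^{-s}*\nu$ is bounded and $p\ge1$ on $K\cap B$. Let $\phi=\rho^2-|x|^2+\Lambda|\cdot|^{2-s}*\nu$. The last term tends to zero in $C^1_{loc}$. Its Hessian is $O(\Lambda p)$ and has trace at least $\Lambda(2-s)^2p$ on every plane. Since $p\to0$ in $L^1_{loc}$, we have $\int_B p\,d\ee\to0$. So \eqref{first} with $X=\phi_+^2\nabla\phi$ gives $\limsup\sigma(B_{\rho/2})\ls1/\Lambda$ for all large $\Lambda$. This contradicts (1).

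(3) Otherwise the unscaled area is $O(U^2r)$ near a point of $\spt\mu_\infty$. If $U\le r^{1/8}$, then $K$ is covered there by $O(r^{5/4})$ unit balls, contrary to (2). If $U\ge r^{1/8}$, let $a(x,\rho)=\int\varphi(|y-x|/\rho)\,d\sigma(y)$ with a decreasing cutoff function $\varphi$. A radial field in \eqref{first} gives $2a-\rho\partial_\rho a\ls\ee(B_\rho(x))$. For $x\in\Sigma$, the ratio $a/\rho^2$ is $\gs1$ at $\rho=1$ and $o(1)$ at $\rho=\theta r$, for any small fixed $\theta$. Therefore
\[
1\le\int_1^{\theta r}\frac{\ee(B_\rho(x))}{a(x,\rho)}\frac{d\rho}\rho .
\]
Integrate in $d\sigma(x)$ and use $\int_{B_\rho(y)}a(x,\rho)^{-1}d\sigma(x)\ls1$. By \eqref{nearK} the area is $\ls\theta^\alpha U^2r+Ur\log r$, contrary to (1).
\end{proof}

We call balls $B_\ell$ with $\ell\to\infty$ \emph{regular} if $|\nabla u|\ls\ell^{-1/2}$ in them and each point of $\Sigma\cap B_\ell$ lies on a graph of slope at most one over a disc of radius $c\ell$. In slightly smaller balls, Lemma \ref{weak} then applies everywhere. After rescaling by $\ell$, the mid-surfaces are bounded in $W^{2,p}$ for all $p<\infty$ by \eqref{force}, and the faces are bounded in $C^{1,1/2}$.

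Let $u^0$ be harmonic off $K$, zero on $K$, and equal to $u$ on the boundary of the ball. Then $u-u^0=o(\ell^{-1/2})$. At a point of a face adjacent to a gap of width $g\gs1$, \eqref{profile} and boundary estimates give
\begin{equation}\label{gap}
\partial_nu=\partial_nu^0+o(\ell^{-1/2}),\qquad|\partial_nu^0|\ls\min(1,g/\ell)\,\ell^{-1}\sup_{B_\ell}|u| .
\end{equation}
The factor $g/\ell$ arises because the gap fills a small fraction of the ball at all scales between $g$ and $\ell$. By \eqref{profile}, $\partial_3u$ is monotone across the layers. In narrower gaps it therefore lies between its values in the nearest gaps of width $\gs1$, which exist by Proposition \ref{area}.

\begin{proposition}[$\eps$-regularity]\label{epsreg}
There is $\eps_0>0$ such that $B_{r/4}(x_0)$ is regular whenever $x_0\in K$, $r\to\infty$, $r\le L$ and $U(x_0,r)\le\eps_0\sqrt r$.
\end{proposition}

\begin{proof}
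Consider a blow-down centred on $K$ with $U=U(x_0,r)=o(\sqrt r)$. By Lemma \ref{needs}(3), $u_\infty$ is harmonic off $Y$. Since $u_\infty(0)=0$, it vanishes for $|x|<\dist(0,Y)$. Lemma \ref{barrier} thus gives $u_\infty\le C|x|$. By compactness there are $\theta,\eps,C$ such that $C\le U(x,\rho)\le\eps\sqrt\rho$ implies $U(x,\theta\rho)\le\theta^{3/4}U(x,\rho)$ for $x\in K$, $\rho\le L$. Iterating under the hypothesis of the proposition, we get
\begin{equation}\label{decay}
U(x,\rho)\ls1+\rho^{3/4}r^{-1/4}\qquad\text{for }x\in K\cap B_{3r/4}(x_0),\ \rho\le r/4 .
\end{equation}

For $x\in\Sigma$ let $\varrho(x)$ be the radius of the largest intrinsic ball on which $|n-n(x)|\le\frac1{10}$, and let $\varrho=\infty$ off $\Sigma$. Set $\ell(x)=\min(\varrho(x),|\nabla u(x)|^{-2})$. If the claim fails, point picking yields $x\in B_{r/3}(x_0)$ with $\ell=\ell(x)=o(r)$ and $\ell(\cdot)\ge\ell/2$ on $B_{R\ell}(x)$, where $R\to\infty$. By \eqref{decay} and interior estimates, $d(x)\ls\ell$. Lemma \ref{bounded} shows that $\ell\to\infty$.

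The balls of radius comparable to $\ell$ around $x$ are regular, and $u=o(\sqrt\ell)$ in them. By \eqref{gap}, $\nabla u=o(\ell^{-1/2})$ on $\Sigma$, and hence also off $\Sigma$, where $|\nabla u|$ is subharmonic. So $\varrho(x)=\ell$. By \eqref{force} the rescaled films converge in $C^1$ to a minimal lamination of bounded curvature with a non-flat leaf. By (R2) this leaf is proper and is the only one. Lemma \ref{transport}, in which now $\CC$ and the error are $o(\ell^2)$, shows that it is stable. This contradicts (R1).
\end{proof}

For a blow-down with $U=\sqrt r$, let $Z$ be the set of $p\in K_\infty$ such that $\sup_{B_\rho(p)}u_\infty\ge\frac{\eps_0}2\sqrt\rho$ for all small $\rho$. Proposition \ref{epsreg} applies near every point of $K_\infty\setminus Z$, so $Z$ is closed. By \eqref{holder}, $\mu_\infty(B_{\rho}(p))\gs\rho^{3/2}$ on $Z$, so $\mathcal H^2(Z)=0$. By Lemma \ref{barrier}, $Z\cap Y=\emptyset$.

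\begin{lemma}[No field on infinite stacks]\label{stack}
Let $U=\sqrt r$ and $p\in Y$. Then $\sqrt r\,|\nabla u|\to0$ along every sequence of points of $K$ whose rescalings tend to $p$. In particular, no ball in $\{u_\infty>0\}$ has $p$ on its boundary.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{gap}, some film tends to $p$, has a gap of width $\gs r$ on one side, say above, and satisfies $\sqrt r|\nabla u|\ge c$ on that face near $p$. Since $p\in Y$, the next three films below also tend to $p$. Let $f_0>f_1>f_2>f_3$ be the rescaled mid-surfaces. By Proposition \ref{area}, either the middle gap or both outer gaps have unscaled width $\gs1$. So the field in the middle gap is small near $p$, by \eqref{gap}. In each outer gap the field is either small or asymptotically equal on both sides. Adding the equations \eqref{force} gives, in the limit,
\[
\HH f_0+\HH f_1-\HH f_2-\HH f_3\le-c'\quad\text{near }p.
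\]
In tangent coordinates at $p$ we have $\HH f_j=\Delta f_j+\dv O(|x'|^{3/2})$. The means of $f_0+f_1-f_2-f_3\ge0$ over small circles are then negative, which is absurd. The last assertion follows from \eqref{gap} and Hopf's lemma.
\end{proof}

\subsection{The size of the multiplier}

Call a function or field \emph{tame} if, within distance $L$ of $K$, it is $O(L)$ and has bounded first and second derivatives. Put $\|X\|^2=Q(\psi_X)$. We have $\sum_i\PP(fe_i)=\int|\nabla_\Sigma f|^2d\sigma$, and $\sum_i\CC(fe_i)=0$ because $G$ is harmonic. Lemma \ref{transport}, stability and \eqref{linear} give, for tame $X,X',f$,
\begin{equation}\label{CS}
\begin{gathered}
\BB(X)\ge-CV\log L,\qquad|\BB(X,X')|\le\|X\|\,\|X'\|+CV\log L,\\
\|Sx\|^2\ls V,\qquad\|fe_i\|^2\ls\int|\nabla f|^2d\sigma+V\log L .
\end{gathered}
\end{equation}

\begin{proposition}\label{size}
For some $\gamma\in(0,1)$ we have $\sqrt L\ls\lambda\ls L^{1-\gamma}$. In particular $V\sim\lambda L\ls L^{2-\gamma}$.
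\end{proposition}

\begin{proof}
If $\lambda=o(\sqrt L)$, then Proposition \ref{epsreg}, \eqref{gap} and \eqref{force} show that $K/L$ converges to a compact union of complete minimal surfaces. This is impossible. Now $V\sim\lambda L$ follows from \eqref{holder} and $\lambda\ge V/L-C$.

Suppose that $\lambda=L^{1-o(1)}$. By \eqref{linear} and $2D=\lambda V-\int u\,d\mu$ we have $P\sim D\sim\lambda V=L^{3-o(1)}$. We shall show that the area concentrates near a sphere, contrary to Proposition \ref{area}. Put the origin at the centre of mass. Write $\langle g\rangle=\frac12\iint gG$, and $a\approx b$ if $|a-b|\ls L^{-c}P$ for some $c>0$. By \eqref{CS}, $\BB(Sx,X)\approx0$ for tame $X$.

\emph{Step 1.} Let $\Psi=|\cdot|*\mu$, so that $|\nabla^3\Psi|\ls\log L$ and $J(Sx\cdot n)=S:\nabla^2\Psi+O(1)$. For $x\in K$ let $\psi_x$ be the average of $\rho\sim L^{3/4}$ bumps of unit mass on $\Sigma$, placed at distances about $1,2,\dots,\rho$ from $x$. Then $Q(\psi_x-\psi_y)\ls\rho^{-1}\log L$. Pairing with $Sx\cdot n$ shows that $S:\nabla^2\Psi$ oscillates on $K$ by at most $C\rho\log L+C(V\rho^{-1}\log L)^{1/2}$.

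Its mean is $-2\langle\hat z\cdot S\hat z\rangle/V$. By \eqref{first}, $\BB(Sx,x)=3\langle\hat z\cdot S\hat z\rangle$, so the mean is $O(L^{1/2})$ by \eqref{CS}. Since $\Delta\Psi=2(\lambda-u)$, the field $F=\lambda^{-1}\nabla\Psi-\frac23x$ satisfies $|\nabla F|\ls L^{-1/6}$ within unit distance of $K$. Also $\int F\,d\mu=0$.

\emph{Step 2.} Let $f$ be a component of $F$, mollified at scale one. It is tame. Using \eqref{sumS} one checks the identities
\begin{align*}
\tfrac12\iint(\delta f)^2\,x\cdot\nabla^2G\,x&=\sum_i\big[\CC(fe_i,fx_ix)-\tfrac12\CC(f^2e_i,x_ix)\big],\\
\tfrac1{12}\iint(\delta f)^2\,x\cdot\nabla^2G\,y&=\sum_S\big[\CC(fSx)-\CC(Sx,f^2Sx)\big].
\end{align*}
Divide them by $L^2$. In the corresponding combinations of $\PP$ every term contains $\nabla f$, so we may replace $\CC$ by $\BB$. By \eqref{CS}, the first expression is $\approx0$ and the second is $\ge-CL^{-c}P$. Since $z\cdot\nabla^2G\,z=2G$, it follows that $L^{-2}\langle(\delta f)^2\rangle\approx0$. Hence $\int|F|^2d\mu\ls L^{2-c}V$.

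\emph{Step 3.} Let $\bar x=(x+y)/2$, let $x^T$ be the tangential part of $x$, and set
\[
L^2(a_1,a_2,b_1,b_2,b_3)=\Big(\int|x|^2d\sigma,\ \int|x^T|^2d\sigma,\ \langle|\bar x|^2\rangle,\ \langle(\bar x\cdot\hat z)^2\rangle,\ \tfrac14\langle|z|^2\rangle\Big).
\]
We have $L^{-2}\lambda\int|x|^2d\mu\approx2(b_1+b_3)$. Moreover $\int x\cdot\nabla\Psi\,d\mu=4L^2b_3$ and $\int x\cdot\nabla^2\Psi\,x\,d\mu=2L^2(b_1-b_2)$. Steps 1 and 2 therefore give $b_1\approx2b_3$ and $b_2\approx0$. Equation \eqref{first} with $X=|x|^2x$ and the relation $L^{-2}\sum_S\BB(Sx,(x\cdot Sx)x)\approx0$, evaluated by \eqref{sumS}, read
\[
2a_1+2a_2\approx b_1+2b_2+b_3,\qquad4a_1-8a_2-5b_1+17b_2+4b_3\approx0 .
\]
Thus $a_1+a_2\approx\frac32b_3\approx a_1-2a_2$, and so $a_2\approx0$.

\emph{Step 4.} Let $R^2$ be the $\mu$-mean of $|x|^2$ and $g=(|x|^2-R^2)^2/L^4$. Since $2\bar x\cdot z=|x|^2-|y|^2$, the relation $b_2\approx0$ gives $\lambda\int g\,d\mu\approx0$. By \eqref{first} with $X=gx$,
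\[
\int g\,d\sigma\ls a_2+\lambda\int g\,d\mu+\sqrt{b_2D}+V\approx0 .
\]
So half of the area lies in a spherical shell which is covered by $O(L^{3-c})$ unit balls. Proposition \ref{area} gives $P\ls L^{3-c}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a unit vector $e$ let
\[
\Gamma_e(f)=\int(n\cdot e)\,e\cdot(n\times\nabla f)\,d\sigma .
\]
Complete $e=e_3$ to an oriented orthonormal basis and put $S_j=e_j\otimes e_3+e_3\otimes e_j$. In $\BB(S_2x,fe_1)-\BB(S_1x,fe_2)$ the Coulomb terms cancel identically, and the remaining terms equal $4\Gamma_e(f)$. By \eqref{CS},
\begin{equation}\label{Gamma}
|\Gamma_e(f)|\ls\Big(V\int|\nabla f|^2d\sigma\Big)^{1/2}+V\log L\qquad\text{for tame }f.
\end{equation}
We call a blow-down \emph{umbilic} if it is defined on $\R^3$, $U=\sqrt r$, $\mu_\infty\ne0$, and the limit varifold satisfies $\Gamma_e(f)=0$ for all $e$ and all $f\in C^2_c(\R^3\setminus Y)$.

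\begin{proposition}[Rigidity]\label{rigid}
Consider an umbilic blow-down such that $Z=\emptyset$ or $u_\infty$ has polynomial growth. Then, up to translation, $u_\infty=c\,(1-R/|x|)_+$ with $c,R>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Spheres and planes.} Off $Y\cup Z$, the set $K_\infty$ is locally a finite union of ordered $W^{2,p}$ graphs. Their second fundamental forms agree almost everywhere where they meet. Integrating by parts in $\Gamma_e$ gives $e^T\cdot(n\times Ae^T)=0$ for all $e$. So each graph is a piece of a sphere or a plane. By \eqref{first}, on a piece of multiplicity $\vartheta$,
\begin{equation}\label{jump}
8\pi\vartheta H=|(\nabla u_\infty)_+|^2-|(\nabla u_\infty)_-|^2 .
\end{equation}
The force on a spherical piece is a nonzero constant. By Lemma \ref{stack}, such a piece never reaches $Y$ when it is continued.

Suppose that $u_\infty>0$ on exactly one side of some piece. By \eqref{jump} and Hopf's lemma, the piece is spherical and $|\nabla u_\infty|$ is constant on it. By uniqueness for the Cauchy problem, $u_\infty=c(1-R/|x|)$ in the adjacent component of $\{u_\infty>0\}$. That component must be $\{|x|>R\}$, and the claim follows. We show that the remaining case is impossible. In that case $u_\infty>0$ in $O\setminus K_\infty$ for every component $O$ of $\R^3\setminus Y$ in which $u_\infty\not\equiv0$, because closed $\mathcal H^2$-null sets do not separate.

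\emph{Step 2: $Z$ is empty.} Polarizing $\Gamma_e$ in $e$ and inserting the derivatives of a vector field $\mathsf a$ gives $\int\dv_\Sigma\operatorname{curl}\mathsf a\,d\sigma=0$. By \eqref{first}, $\dv T_\infty$ is curl free off $Y$. Near $Y$ it is a measure which gives no mass to $Y$, by Lemma \ref{stack}. It is there a sum of constant normal forces on whole spherical sheets, so it is again curl free. Hence $\dv T_\infty=\nabla\varpi$ in $\R^3$, with $\varpi\in L^{1+\alpha/4}_{loc}$ constant on each component of $\{u_\infty>0\}$.

Suppose that $p\in Z$. By assumption and (R3) there are finitely many components. Near $p$ they have full measure, and their boundaries lie in $K_\infty$, on which $\mathcal H^2$ is bounded by the limit area. So $|\nabla\varpi|$ is bounded by a multiple of that area, and the limit varifold has bounded mean curvature near $p$. Its support contains $p$, by Lemma \ref{needs}(1). Lemma \ref{barrier} now contradicts $p\in Z$.

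\emph{Step 3.} A spherical piece would now continue to a full sphere, with $u_\infty=0$ inside. So all pieces in $O$ are planar. Suppose that a ball in $O$ has a boundary point $p\in Y$. The films accumulating at $p$ produce a leaf in $Y$, so all leaves through $p$ are tangent to the ball. By Lemma \ref{stack}, infinitely many disjoint planar pieces then cut the ball and accumulate at $p$. By \eqref{jump}, $u_\infty$ with alternating signs is harmonic in the ball, and hence odd with respect to each plane. The two neighbors of each plane are therefore mirror images. The planes follow each other at a constant distance or angle, and cannot accumulate.

So $Y=\emptyset$, and $K_\infty$ is a locally finite union of parallel planes. For balls $B_{2\rho}$ that meet only a given one of them, Lemma \ref{shear} gives $\mu_\infty(B_\rho)^2\ls\vartheta\rho^3$. If this is the only plane, then $u_\infty=c|x_3|$ and the inequality fails for large $\rho$. Otherwise $u_\infty$ is unbounded in an adjacent slab, and it fails for suitable balls of fixed radius.
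\end{proof}

\begin{lemma}[The thin shell]\label{shell}
No blow-down with $U=\sqrt r$ has the limit $c\,(1-R/|x|)_+$ with $c,R>0$.
\end{lemma}

\begin{proof}
All points are regular, and the outermost film converges to the sphere. It is closed, so it is all of $\Omega$. Let $E=r^{-1/2}$, and let $u^0$ be harmonic outside the shell, zero on and inside it, and $\lambda$ at infinity. The rescaled faces are bounded in $C^{1,1/2}$. So $\varsigma=\partial_nu^0/4\pi$ oscillates by $O(E^2)$ on unit discs of the outer face. By \eqref{gap} and \eqref{profile}, both $\varsigma$ and $h$ equal $h_0(1+o(1))$ with a constant $h_0\sim E$.

We claim that $M=\max_K|u|\ls E^2$. Suppose that $M/E^2\to\infty$, and take tangent coordinates at a maximum point. On bounded discs the slopes are $O(E)$. Put $w=(u-u^0)/M$ and $g=(h-\varsigma(0))/M$. Then $|w|\le1$, and $-\Delta g=2w+o(1)$ on the film by \eqref{thick}. Moving the charge of a bounded piece of film to its outer face changes its potential by $O(E^2)$. So locally $w$ is, up to $o(1)$, a harmonic function minus the single layer potential of $g$. It follows that $g$ is bounded as a distribution, and hence in $C^1$, uniformly on unit discs. We obtain a bounded solution of \eqref{system} with one plane and $|w(0)|=1$. In the proof of Lemma \ref{weak} we saw that there is none.

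Thus the rescaled mean curvatures $ru_\pm$ are bounded. Their averages tend to $\pm2/R$, because both faces converge to the sphere in $C^1$. Integrating \eqref{profile} across the film, we find
\[
\int u\,d\mu=\int_{\partial B_{Rr}}\Big(\frac h2(u_++u_-)-\frac\pi3h^3+o(E^3)\Big)=-\Big(\frac\pi3+o(1)\Big)h_0^3\,|\partial B_{Rr}|<0 .
\]
This contradicts \eqref{linear}.
\end{proof}

It remains to find a blow-down as in Proposition \ref{rigid}. Call $y$ \emph{admissible} if $d(y)\le2L$ and $u(y)\ge\eps_1\sqrt{d(y)}+C_0$. Here $C_0$ is large, and $\eps_1<\eps_0/4$ is so small that the points with $d=2L$ are admissible; this is possible by Proposition \ref{size}. Fix $s=2-\gamma/2$. For a finite measure $m$ let
\[
\Theta_m(y)=d(y)^{3-s}\sup_{\rho\ge d(y)}\rho^{-3}m(B_\rho(y)).
\]
If $y$ is admissible and $m\ge\mu$ on $B_{5d(y)}(y)$, then \eqref{holder} gives
\begin{equation}\label{lower}
\Theta_m(y)\gs d(y)^{3/2-s}.
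\end{equation}

\begin{lemma}[Choice of scale]\label{select}
Let $y$ be admissible, with $r=d(y)\to\infty$ and $\Theta_m(y)>0$. Suppose that, for every $R$, $\Theta_m(y')\gs\Theta_m(y)$ for all admissible $y'\in B_{Rr}(y)$ with $d(y')\le r$. Then $u(y+r\,\cdot)/\sqrt r$ defines a blow-down on $\R^3$ with $\mu_\infty\ne0$.
\end{lemma}

\begin{proof}
We measure lengths in units of $r$ and put $y=0$. An admissible $y'\in B_R$ with $d(y')\le\theta$ is the centre of a ball with
\begin{equation}\label{dense}
\rho^{-3}m(B_\rho(y'))\gs\theta^{s-3}\sup_{t\ge1}t^{-3}m(B_t).
\end{equation}
For small $\theta$ this forces $\rho\le1$. By Vitali's lemma,
\begin{equation}\label{volume}
|\{y'\in B_R\text{ admissible}:d(y')\le\theta\}|\le C_R\,\theta^{3-s}.
\end{equation}

Let $g=\log\max(1,u/u(y))$. Then $|\nabla g|\ls1/d$, and $g$ is bounded on $B_{1/2}$. By \eqref{volume}, $g$ is bounded in $W^{1,p}_{loc}$ for a fixed $p\in(1,3-s)$. Suppose that $g(y_j)\ge j$ for some $y_j\in B_{R+1}$ and large $j$. By the inequalities of Harnack and Poincar\'e there is $\rho_j\in[d(y_j)/2,1]$ with $\int_{B_{\rho_j}(y_j)}|\nabla g|^p\gs j^p\rho_j^2$. By \eqref{holder} there is a point $y_{j+1}$ within distance $C\rho_j$ with $g(y_{j+1})\ge j+1$. Choose a disjoint Vitali subfamily of the balls with $j_0\le j\le2j_0$. It shows that this part of the chain has diameter $\ls j_0^{1/2}j_0^{-p/2}$, which is summable over dyadic $j_0$. A chain starting in $B_R$ at a large level would thus never leave $B_{R+1}$. This is impossible, since each $u$ is bounded. So $g$ is locally bounded, and $U=u(y)$ defines a blow-down. It has $\mu_\infty\ne0$, as $u_\infty(0)=1$ and $K_\infty\ne\emptyset$.

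Suppose that $U^2/r\to\infty$. Then \eqref{volume} holds for the set $\{u_\infty>0,\ \dist(\cdot,K_\infty)\le\theta\}$. Since $3-s>1$, the set $\{u_\infty>0\}$ has zero perimeter, hence full measure. So $K_\infty$ has Minkowski dimension at most $s$, contrary to Lemma \ref{needs}(2). Thus $U\sim\sqrt r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix six unit vectors $e$ such that the matrices $e\otimes e$ span the symmetric matrices. Call a ball $B$ of dyadic radius $\rho\in[1,L]$ \emph{defective} if $\sigma(B)\le\rho^2\log L$ and $\Gamma_e(f)\ge\rho^2/\log L$ for one of these $e$ and some $f\in C_c^2(B)$ with $|\nabla f|+|\nabla^2f|\le1$. For each $\rho$ choose a maximal disjoint family of defective balls. Applying \eqref{Gamma} to sums of their functions shows that the family has $O(\rho^{-2}V\log^3L)$ members. Let $m$ be $\mu$ plus a point mass $\rho^2$ at the centre of each chosen ball. Its total mass is $O(L^{2-\gamma}\log^4L)$.

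Let $y$ minimize $\Theta_m$ among admissible points, up to a factor two, and let $r=d(y)$. Comparison with a point where $d=2L$ gives $\Theta_m(y)\le L^{-\gamma/3}$. By \eqref{lower}, $r\ge L^c$. Moreover $m(B_{Rr}(y))\le R^3r^s$ for $R\ge1$. As $s<2$, no defective ball of radius at least $r/\log L$ lies in $B_{r\log L}(y)$. The blow-down given by Lemma \ref{select} is therefore umbilic. If $Z=\emptyset$, then Proposition \ref{rigid} and Lemma \ref{shell} give a contradiction.

If $p\in Z$, we select once more, in the units of this blow-down. For arbitrarily small fixed $\rho$ there are admissible points near $p$ with $d\to\rho$. Let $m'=\mu|_{B_2(p)}$. Among the admissible $y'\in B_1(p)$ with $d(y')\le2\rho$, minimize
\[
\Theta_{m'}(y')\,\dist(y',\partial B_1(p))^{-4}
\]
up to a factor two. The minimum is $O(\rho^{-s})$. By \eqref{lower}, the minimizer has distance $\gs\rho^{1/2}$ from $\partial B_1(p)$ and satisfies $d(y')\ge\rho^C$. Now let $\rho\to0$ slowly. Lemma \ref{select} applies at $y'$ and yields a second umbilic blow-down.

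If its set $Z$ is not empty, then it has admissible points with arbitrarily small $d$ at bounded distance. By \eqref{dense} for one of them, $\sup_{t\ge1}t^{-3}\mu_\infty(B_t)<\infty$. So $u_\infty$ has polynomial growth, by \eqref{holder}. In either case Proposition \ref{rigid} applies, and Lemma \ref{shell} gives the final contradiction.
\end{proof}

\appendix
\section{Proof of Proposition \ref{area}}

Fix a small $w_0>0$. Consider the points $x\in\Sigma$ whose normal line meets $\Sigma$ in consecutive points $y_1<y_2=x<\dots<y_6$, ordered along $n(x)$, with $|y_6-y_1|<w_0$. For these put
\[
\Phi(x)=\log\big(|y_5-y_1|\,|y_6-y_2|\big).
\]
It suffices to bound $\Phi$ from below. Suppose that $\Phi(x)\to-\infty$. Let $f_1<\dots<f_6$ be the sheets near $x$, and put $w=f_5-f_1$ and $w'=f_6-f_2$. We have $\HH f_i=u$ for odd $i$ and $\HH f_i=-u$ for even $i$.

\emph{Step 1: The limit is trivial.} Five consecutive sheets coalesce. By Lemma \ref{flat}, their leaf is a plane $\{x_3=0\}$ on which $u=0$. The normalized differences $f_{i+2}-f_i$ converge to positive solutions of $\Delta\omega=\pm(\partial_3u)\omega$, and both signs occur. The geometric mean of two such solutions is superharmonic, hence constant. This forces both to be constant, so $\partial_3u=0$ on the plane.

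The remaining sheet bounds a liquid layer of thickness $h\ge0$ adjacent to the plane. In it $u=2\pi x_3^2$, by uniqueness for the Cauchy problem. So $\HH h=-2\pi h^2$ where $h<2w_0$, and the slope is bounded there. The bounded supersolution $\min(h,2w_0)$ in $\R^2$ is constant, whence $h=0$.

Thus, on every fixed disc, all $f_i\to0$ in $C^2$, and $u,\nabla u\to0$ between $f_1$ and $f_6$. Moreover $w/w(0)$ and $w'/w'(0)$ tend to $1$ in $C^1$, since their limits are positive and harmonic.

\emph{Step 2: An integral inequality.} Between the sheets $f_2$ and $f_5$ we replace $u$ by the harmonic function with the same boundary values. We do this once, for the whole layer over $\{\Phi<-C\}$. The new function is subharmonic, has the same values on $f_1,f_2,f_5,f_6$, and still tends to zero together with its gradient. Define
\begin{gather*}
h=(h_1,h_2)=(f_2-f_1,\ f_6-f_5),\qquad f=\tfrac12(f_1+f_2),\qquad W=w(0)+w'(0),\\
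f^t=f_1+tw,\qquad u^t=u(\cdot,f^t),\qquad\bar u^t=(1-t)u^0+tu^1\qquad(0\le t\le1).
\end{gather*}
Primes denote the same quantities for the pair $(f_2,f_6)$. Let $\|u\|^2=\int_0^1(u^t)^2+(u'^t)^2\,dt$ and
\[
\GG=|\nabla\log w|^2+|\nabla\log w'|^2+\|u\|^2+|h|^2/W+|\nabla h|^2/\sqrt W .
\]
Fix $0\le\eta\in C_c^2(\R^2)$. We call terms of size $o(1)\int_{\spt\eta}(\GG+|\nabla f|^2)$ \emph{negligible}, and write $\simeq$ and $\preceq$ for relations up to such terms. Note that $\nabla f^t$ and $\nabla f'^t$ equal $\nabla f+o(1)\sqrt\GG$. We claim that
\begin{equation}\label{super}
\int(\log ww'-|\nabla f|^2)\Delta\eta+c\int\eta\,(\GG+|\nabla^2f|^2)\preceq0 .
\end{equation}

Let $\tau$ be $(x_3-f_1)/w$ truncated to $[0,1]$, define $\tau'$ likewise, and let $\zeta=\tau-\tau'\ge0$. Testing the equations for $w$ and $w'$ with $\eta/w$ and $\eta/w'$ gives
\begin{align*}
\int\log(ww')\Delta\eta+\int\eta\,(|\nabla\log w|^2+|\nabla\log w'|^2)&\simeq\int_{\R^3}\eta\,\partial_3u\,\partial_3\zeta\\
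&=-\int_{\R^3}\eta\zeta\Delta u-\int_{\R^3}\nabla'u\cdot\nabla'(\eta\zeta).
\end{align*}
The first term on the right is at most $-c\int\eta|h|^2/W$. In the second we use $\nabla'\tau=-\nabla f^t/w$, $\nabla u^t=\nabla'u+o(1)\nabla f^t$ and $\Delta f^t=\bar u^t+o(1)(|\nabla f_1|^2+|\nabla f_5|^2)$. For the other pair, $\Delta f'^t$ equals $-\bar u'^t$ up to a similar error. Integrating by parts, the second term becomes, up to negligible terms,
\[
-\int\!\!\int_0^1\eta\,(u^t\bar u^t+u'^t\bar u'^t)-2\int\!\!\int_0^1\nabla\eta\cdot(u^t\nabla f^t-u'^t\nabla f'^t)+\int_{\R^3}u\zeta\Delta\eta .
\]
The last two integrals are negligible, because $\int_0^1(u^t-u'^t)\,dt=-\int\zeta\partial_3u\,dx_3=O(|h|)$ and $\int|u|\zeta\,dx_3\ls|h|\,\|u\|$.

To treat the first integral, let $\KK$ be the inverse of $-\partial_t^2$ on $(0,1)$ with zero boundary values. Let $(\cdot,\cdot)$ denote the scalar product of $L^2(0,1)$. For $g=g(x',t)$, testing $\Delta u$ with $\eta w\KK g$ between $f_1$ and $f_5$ gives
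\begin{equation}\label{dual}
\int\eta\,(\bar u-u,g)=\int w\,\big(\nabla'u,\nabla'(\eta w\KK g)\big)+O\Big(\int\eta|h|\,(g,g)^{1/2}\Big),
\end{equation}
where $\nabla'=\nabla-w^{-1}\nabla f^t\,\partial_t$. Take $g=u$ and put $b^2=w^2(\nabla'u,\KK\nabla'u)\ge0$. When the derivative falls on $\KK u$, we get at least $\frac12\int\eta b^2$ up to negligible terms. When it falls on $\eta w$, we get $\frac12\int w\nabla(\eta w)\cdot\nabla(u,\KK u)$ up to negligible terms, and this is negligible after an integration by parts. Hence
\[
\int\eta\,\big((u,u)+\tfrac12b^2\big)\preceq\int\eta\,(u,\bar u).
\]
Next take $g=(4-6t)h_1$ in \eqref{dual}, so that $(\bar u,g)=h_1u^0$. Testing \eqref{thick} with $\eta h_1$ and using $|\nabla\eta|^2\ls\eta$, we obtain
\[
\int\eta|\nabla h_1|^2\ls\int_{\spt\eta}\eta|h|\,\|u\|+Wb\,(\eta|\nabla h|+\sqrt\eta\,|h|)+W|h|(|\nabla f|+\sqrt\GG)+|h|^2 .
\]
So $W^{-1/2}\int\eta|\nabla h_1|^2\preceq C\int\eta(|h|^2/W+\|u\|^2+b^2)$. The pair $(f_2,f_6)$ is treated in the same way. Finally, $\Delta f=o(1)(|h|+|\nabla h|+|\nabla f|)$, which gives $\int|\nabla f|^2\Delta\eta\simeq2\int\eta|\nabla^2f|^2$. Together these estimates prove \eqref{super}.

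\emph{Step 3: Maximum principle.} For $x$ with $\Phi(x)$ very negative, choose the vertical direction so that $\nabla f$ has mean zero on the disc $B_2'$ around $x$. Set $\NN(x)=\int_{B_2'}(\GG+|\nabla f|^2)$. This function is continuous, positive and bounded, the last because $|\nabla h_i|^2\ls h_i$. Let $k_\rho$ be a smooth radial probability density on $\R^2$ which is positive exactly on $B'_\rho$. Let $\mathsf A_\rho$ be the normalized average over the sheet through $x$ with weight $k_\rho(|x-y|)$.

Take $\eta$ with $\Delta\eta=k_3*k_1-k_1$; it is positive in $B_4'$ and zero outside. Passing from normal lines to vertical ones gives $\Phi=\log ww'-|\nabla f|^2+o(1)(\GG+|\nabla f|^2)$. Replacing averages over the sheet by averages over the plane costs $O(\int_{B_4'}|\nabla f_2|^2)$ times the oscillation of $\Phi$, which is $o(1)$. Changing the vertical by a small angle $\beta$ changes the local $L^2$ norm of $\sqrt\GG$ by a bounded factor plus $O(\beta)$. The angle between the verticals of two overlapping discs is controlled by their values of $\sqrt\NN$. Thus $\int_{B_4'}(\GG+|\nabla f|^2)\ls\NN+\mathsf A_3\NN$. By Poincar\'e's inequality, \eqref{super} becomes
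\[
\mathsf A_3\mathsf A_1\Phi-\mathsf A_1\Phi\le-2c\,\NN+o(1)(\NN+\mathsf A_3\NN)
\]
along every sequence of points with $\Phi\to-\infty$, with a universal $c>0$. Choose these points to minimize $\mathsf A_1\Phi-c\NN$. There the left side is at least $c(\mathsf A_3\NN-\NN)$. Hence $\NN=0$, a contradiction. \qed

\end{document}
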